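\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\les{\lesssim}
\def\jx{\langle x\rangle}
\def\dv{\operatorname{div}}
\def\curl{\operatorname{curl}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\bv{\mathbf v}

\begin{document}

\title{\bf Global stability and semiclassical limit of the multi-fluid Euler--Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The undamped Euler--Maxwell system for any number of charged fluids is studied in $\R^3$. We prove that small perturbations of a constant state with zero generalized vorticity exist globally and scatter whenever the sound speeds are distinct. No other condition on the masses, charges, pressure laws or speed of light is needed. When the Bohm potential is added and lighter species have larger sound speeds, the estimates are uniform in the Planck constant, and the quantum solutions converge to the classical one uniformly for all $t\ge0$.
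\end{abstract}

\noindent\textbf{Key words}: Euler--Maxwell system; quantum hydrodynamics; global existence; semiclassical limit.

\section{Introduction}

A plasma usually contains electrons and several kinds of ions. If collisions are neglected, its fluid description couples one compressible Euler system for each species to Maxwell's equations. At high densities or small scales the Bohm potential is added to the momentum equations \cite{Ha}. In this paper we consider the resulting model for $S\ge1$ species,
\begin{gather}
\partial_t\rho_a+\dv(\rho_au_a)=0,\label{e1}\\
\partial_tu_a+u_a\cdot\nabla u_a+\nabla h_a(\rho_a)=e_a(E+u_a\times B)+\frac{\eps_a^2}{2}\nabla\frac{\Delta\sqrt{\rho_a}}{\sqrt{\rho_a}},\label{e2}\\
\partial_tB+\curl E=0,\qquad \partial_tE-c_0^2\curl B=-\sum_ae_a\rho_au_a,\label{e3}
\end{gather}
where $(x,t)\in\R^3\times\R^+$ and $a=1,\dots,S$. The unknowns are the mass densities $\rho_a$, the velocities $u_a$ and the fields $E,B$. The function $h_a$ is the enthalpy, $e_a\ne0$ is the charge-to-mass ratio, and $c_0>0$ is the speed of light. Moreover $\eps_a=\mu_a\eps$, where $\eps\in[0,1]$ is the scaled Planck constant and $\mu_a>0$ is the inverse particle mass. For $\eps=0$ this is the classical multi-fluid Euler--Maxwell system. We perturb a constant state $(\rho_a^*,0,0,0)$, $\rho_a^*>0$, under the constraints
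\begin{equation}\label{con}
\dv E=\sum_ae_a(\rho_a-\rho_a^*),\qquad \curl u_a+e_aB=0,
\end{equation}
which are preserved by the flow. The first is Gauss's law, with a constant background charge if $\sum e_a\rho_a^*\neq0$. The second says that the generalized vorticities vanish, and it implies $\dv B=0$.

We first recall the classical case. A neutral gas can form singularities from arbitrarily small smooth data \cite{Si}. Guo \cite{Gu} found that the electric field prevents this for the electron Euler--Poisson system, and Guo and Pausader \cite{GP} treated the ion system. The one-fluid Euler--Maxwell system was solved by Germain and Masmoudi \cite{GM} and by Ionescu and Pausader \cite{IP}. Deng \cite{De} treated multispeed Klein--Gordon systems, using rotation vector fields.

With two or more fluids, acoustic waves appear. The closest result to ours is the theorem of Guo, Ionescu and Pausader \cite{GIP} for two fluids; see also \cite{GIP2}. It assumes quadratic pressure laws, a mass ratio at most $10^{-3}$, a temperature ratio in $[1,100]$, and a lower bound on the speed of light. Its proof analyses the space-time resonances, whose geometry depends on the parameters. We know of no global result for general parameters, or for three or more fluids. Both cases are settled here, provided that the sound speeds are distinct. This condition cannot simply be dropped (Remark \ref{r:sharp}).

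We turn to the semiclassical limit. Without damping, it has been justified on bounded time intervals; see \cite{Gr,LL,AV}. There are also global results at fixed capillarity, such as \cite{AuH}. Estimates uniform in a small viscosity were obtained for the Navier--Stokes--Poisson system in \cite{RS}. Here the small term is dispersive. It creates new resonances at frequencies of order $\eps^{-1/2}$ and does not damp them.

Our starting point is the method by which Zhang, Li and Zhang \cite{ZLZ}, following \cite{LM}, obtained global estimates uniform in $\eps$ for the \emph{damped} bipolar quantum Euler--Poisson model. They estimate $\sqrt{\rho_a}$ through a fourth-order wave equation and recover $u_a$ from its divergence and curl. In that equation the fourth-order term has constant coefficients, there is no third-order term, and Gauss's law reduces the electric coupling to order zero. In \cite{ZLZ} all integrability in time comes from the friction.

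We observe that the same formulation supplies a substitute for friction. The linear coupling is a constant symmetric matrix, so it drops out against an antisymmetric Morawetz multiplier. This gives local energy decay at the highest order, uniformly in $\eps$. For nondispersive waves such estimates miss global existence by a logarithm \cite{KSS,MS}. We show that every branch of \eqref{e1}--\eqref{e3} disperses at least weakly in the radial direction, and that this removes the logarithm. The use of angular regularity to improve dispersive estimates comes from \cite{Ste,GLNW,GHN}. We need no normal form and no information on resonances.

Section 2 contains the main results and some standard lemmas. The proofs are given in Section 3.

\medskip\noindent\textbf{Notations:} $\|\cdot\|$ is the norm of $L^2(\R^3)$ and $\jx=(1+|x|^2)^{1/2}$. The letter $Z$ stands for the fields $\partial_i$ and $\Omega_{ij}=x_i\partial_j-x_j\partial_i$, acting componentwise. The space $H_Z^k$ has the norm $\|f\|_k=\sum_{|\alpha|\le k}\|Z^\alpha f\|$. For $K\in2^{\mathbb Z}$, $P_K$ is a radial Littlewood--Paley projection to $K/2\le|\xi|\le2K$, and $K_-=\min(K,1)$. We write $f_K=P_Kf$ for $K<1$ and $f_1=\sum_{K\ge1}P_Kf$. Thus $f=\sum_{K\le1}f_K$, and we set $f_{\le L}=\sum_{K\le L_-}f_K$. The Leray projection is $\mathbb P$, and $\mathbb Q=I-\mathbb P$. Constants in $\les$ are independent of $\eps$, $K$ and the time interval, unless stated otherwise.

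\section{Main results and preliminaries}

\subsection{Main results}

Let $h_a$ be smooth near $\rho_a^*$, with $h_a(\rho_a^*)=0$. We assume that the sound speeds, defined by $c_a^2=\rho_a^*h_a'(\rho_a^*)>0$, are distinct, and we label the species so that
\begin{equation}\label{H1}
0<c_1<\dots<c_S .
\end{equation}
For the quantum system we also assume
\begin{equation}\label{H2}
\mu_1\le\dots\le\mu_S .
\end{equation}
This is no restriction when $\eps=0$, since we may then take $\mu_a=1$. Put $r_a=(\rho_a-\rho_a^*)/\sqrt{\rho_a^*}$ and
\[
W=(r,u,E,B),\qquad U=(W,\eps\nabla r),\qquad V=(U,\nabla U).
\]
The size of the initial data $W_0$ is measured by
\[
\Lambda_0=\|W_0\|_{22}+\sum_{|\alpha|\le20}\big\||\nabla|^{-1/4}Z^\alpha W_0\big\| .
\]

\begin{theorem}[Global existence]\label{T1}
Assume \eqref{H1} and \eqref{H2}. There are $\Lambda_1>0$ and $C,q<\infty$ such that, if $W_0$ satisfies \eqref{con} and $\Lambda_0\le\Lambda_1$, then for every $\eps\in[0,1]$ the system \eqref{e1}--\eqref{con} has a unique global solution with $V\in L^\infty(\R^+;H_Z^{20})$. It satisfies
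\begin{equation}\label{main}
\sup_{t\ge0}\|V(t)\|_{20}+\|\jx V\|_{L^q(\R^+;L^\infty)}\le C\Lambda_0 .
\end{equation}
Moreover, there is a solution $W_+$ of the linearized system such that
\[
\|W(t)-W_+(t)\|+\|W(t)\|_{L^\infty}\to0\qquad\text{as }t\to\infty .
\]
\end{theorem}

\begin{remark}\label{r:sharp}
Take $\eps=0$, $S=2$, $e_1=-e_2$, $\rho_1^*=\rho_2^*$, and the same polytropic law for both species, so that $c_1=c_2$. Every irrotational solution of the compressible Euler equations then solves \eqref{e1}--\eqref{con}, with $\rho_1=\rho_2$, $u_1=u_2$ and $E=B=0$. By \cite{Si}, arbitrarily small smooth compactly supported perturbations can blow up. So Theorem \ref{T1} is false without \eqref{H1}.
\end{remark}

\begin{remark}
All small Schwartz data satisfying \eqref{con} are covered. Compared with \cite{GIP}, we require angular regularity instead of weighted spatial decay, so neither class of data contains the other. We obtain the decay in \eqref{main}, but not the pointwise rate in $t$ proved there.
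\end{remark}

Next we let $\eps\to0$ with the data fixed.

\begin{theorem}[Global semiclassical limit]\label{T2}
Let $W^\eps$ be the solutions given by Theorem \ref{T1}, with $\Lambda_1$ small enough. Then $\sup_{0\le t\le T}\|W^\eps(t)-W^0(t)\|\le C_T\eps^2$ for every $T$, and
\[
\lim_{\eps\to0}\ \sup_{t\ge0}\|W^\eps(t)-W^0(t)\|_{L^\infty}=0 .
\]
\end{theorem}

\subsection{Some lemmas}

The following facts are standard. Let $\mathcal M$ be the class of symbols with $|\partial^\alpha\sigma(\xi)|\le C_\alpha|\xi|^{-|\alpha|}$ for all $\alpha$. This class is stable under commutation with $Z$.

\begin{lemma}[{\cite[Ch.~V]{St}}]\label{L:mult}
If $\sigma\in\mathcal M$, then $\sigma(D)$ is bounded for the norm $\|\jx^sf\|$ when $|s|<3/2$. The operators $\sigma(D)P_K$ are bounded for the norm $\|\jx^sf\|_{L^\infty}$ when $0\le s<3$, uniformly in $K$.
\end{lemma}

\begin{lemma}[Sobolev, Bernstein, Hardy]\label{L:sob}
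We have $\|\jx f\|_{L^\infty}\les\|f\|_3$. For $K<1$ and $0\le s\le1$,
\[
\|\jx^sf_K\|_{L^\infty}\les K^{3/2-s}\|f\|_3,\qquad \|\jx^{-s}f_K\|\les K^s\|f\| .
\]
\end{lemma}

\begin{lemma}[{van der Corput \cite[Ch.~VIII]{St}}]\label{L:vdc}
If $l\ge2$ and $|\phi^{(l)}|\ge\lambda$ on an interval $I$, then $|\int_Ie^{i\phi}\zeta|\le C_l\lambda^{-1/l}(\|\zeta\|_{L^\infty}+\|\zeta'\|_{L^1})$.
\end{lemma}

\begin{lemma}[\cite{AH}]\label{L:trace}
For $k,R>0$,
\[
\int_{|x|\le R}\Big|\int_{S^2}e^{ikx\cdot\nu}g(\nu)\,d\nu\Big|^2dx\les\min(Rk^{-2},R^3)\|g\|_{L^2(S^2)}^2 .
\]
\end{lemma}

\begin{lemma}[\cite{CK}]\label{L:CK}
Suppose that $f\mapsto\int\mathcal K(t,s)f(s)ds$ is bounded from $L^{p_1}(\R;\mathcal B_1)$ to $L^{p_2}(\R;\mathcal B_2)$, where $\mathcal B_i$ are Banach spaces and $p_1<p_2$. Then so is $f\mapsto\int_{s<t}\mathcal K(t,s)f(s)ds$, and its norm is larger by at most a factor $C(p_1,p_2)$.
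\end{lemma}

\section{The proof of the main results}

Under \eqref{con}, equation \eqref{e2} becomes
\begin{equation}\label{bern}
\partial_tu_a+\nabla\Big(\frac{|u_a|^2}2+h_a(\rho_a)-\frac{\eps_a^2}2\frac{\Delta\sqrt{\rho_a}}{\sqrt{\rho_a}}\Big)=e_aE .
\end{equation}
We construct solutions for $\eps>0$ and obtain the case $\eps=0$ as a limit.

\begin{lemma}[Local existence]\label{L:loc}
There is $\delta_*>0$ with the following property. If $0<\eps\le1$, \eqref{con} holds initially and $\|V(0)\|_{20}\le\delta_*$, then there is a unique solution with $V\in C([0,T_\eps];H^{20}_Z)$, where $T_\eps>0$ depends only on $\eps$.
\end{lemma}

\begin{proof}
Constants may depend on $\eps$ in this proof. We solve
\[
i\eps_a\partial_t\Psi_a=\tfrac12(-i\eps_a\nabla+A_a)^2\Psi_a+h_a(|\Psi_a|^2)\Psi_a,\qquad \partial_tA_a=e_aE,
\]
together with \eqref{e3}, in which $\rho_au_a$ is replaced by $\re\big(\overline\Psi_a(-i\eps_a\nabla+A_a)\Psi_a\big)$. The data are $\Psi_a(0)=\sqrt{\rho_a(0)}$ and $A_a(0)=u_a(0)$. The method is the usual one for Maxwell--Schr\"odinger systems; compare \cite{NW}.

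Let $\mathcal H^l=\{f:Z^\alpha f\in H^l,\ |\alpha|\le20\}$. We iterate in a set where $E,B,A_a,\partial_tA_a$ are bounded in $\mathcal H^1$, $\Psi_a-\sqrt{\rho_a^*}$ in $\mathcal H^2$, and $\partial_t\Psi_a$ in $\mathcal H^0$. The current is then bounded in $\mathcal H^1$, which gives the new $E,B,A_a$.

In the Schr\"odinger equation we freeze $A_a$ and the last term. Then $\partial_t\Psi_a$ solves the same linear equation with a source in $\mathcal H^0$, made of $\partial_tA_a\cdot\nabla\Psi_a$, $(\dv\partial_tA_a)\Psi_a$, $A_a\cdot\partial_tA_a\Psi_a$ and the time derivative of the frozen term. The magnetic operator is symmetric, and its commutator with $Z^\alpha$, $|\alpha|\le20$, maps $\mathcal H^0$ to $L^2$. So the energy estimate bounds $\partial_t\Psi_a$ in $\mathcal H^0$. The equation, read as an elliptic one, then bounds $\Psi_a-\sqrt{\rho_a^*}$ in $\mathcal H^2$.

In this last bound, $A_a\in\mathcal H^1$ and the frozen term in $\mathcal H^0$ differ from their initial values by $O(T)$. Hence a suitable set is invariant for small $T$. The same estimates without $Z^\alpha$, applied to differences, give a contraction and uniqueness. Continuity in time follows from the linear equations.

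Finally, $\Psi_a$ has no zeros for small $T$. The functions $\rho_a=|\Psi_a|^2$ and $u_a=A_a+\eps_a\im(\nabla\Psi_a/\Psi_a)$ solve \eqref{e1}, \eqref{bern}, \eqref{e3}, and these equations propagate \eqref{con}. Conversely, every solution arises in this way, its phase being minus the time integral of the bracket in \eqref{bern}, divided by $\eps_a$.
\end{proof}

\subsection{Reformulation of the problem}

Put $b_a=e_a\sqrt{\rho_a^*}$, so that $\dv E=b\cdot r$, and put $G=(r,\nabla U)$. A \emph{quadratic term} is a finite sum of products $\Phi(V)G_iV_l$, with $\Phi$ smooth near $0$ uniformly in $\eps$. We use two forms of the system.

\medskip\noindent\textit{The wave equations.} Fix $a$ and write $\psi=\sqrt{\rho_a}$, $u=u_a$ and $D_t=\partial_t+u\cdot\nabla$. Applying $D_t$ to $D_t\psi=-\frac12\psi\dv u$ gives
\[
\psi_{tt}+2u\cdot\nabla\psi_t+u\otimes u:\nabla^2\psi+\frac{\dv(\psi^2D_tu)}{2\psi}=\frac\psi4(\dv u)^2+\frac\psi2\partial_iu_j\partial_ju_i .
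\]
We insert \eqref{e2} and use $\dv(\psi^2\nabla(\Delta\psi/\psi))=\psi\Delta^2\psi-(\Delta\psi)^2$, as in \cite{ZLZ}. With $n_a=2(\sqrt{\rho_a}-\sqrt{\rho_a^*})$ and $\pi_a(\rho)=\rho h_a'(\rho)$, the result is
\begin{equation}\label{wave}
\partial_t^2n_a-c_a^2\Delta n_a+\frac{\eps_a^2}4\Delta^2n_a+b_a\,b\cdot n+H_an_a=Q_a,
\end{equation}
where
\begin{align*}
H_a&=2u\cdot\nabla\partial_t+\big(u\otimes u-(\pi_a(\rho_a)-c_a^2)I\big):\nabla^2,\\
Q_a&=\frac\psi2(\dv u)^2+\psi\,\partial_iu_j\partial_ju_i+\frac{\eps_a^2(\Delta\psi)^2}{2\psi}+\Big(\frac{2\pi_a}{\psi}+4\psi\pi_a'\Big)|\nabla\psi|^2\\
&\quad-2e_a\nabla\psi\cdot(E+u\times B)-e_a\psi\dv(u\times B)+b_a\,b\cdot n-e_a\psi\,b\cdot r .
\end{align*}
The following are quadratic terms:
\begin{equation}\label{list}
\begin{gathered}
Q_a,\quad r_au_a,\quad\nabla(r_au_a),\quad\nabla|u_a|^2,\quad\partial_tn_a+\sqrt{\rho_a^*}\dv u_a,\\
n-r,\quad\nabla(n-r),\quad\eps\nabla^2(n-r).
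\end{gathered}
\end{equation}

\medskip\noindent\textit{The diagonal form.} Equation \eqref{bern} can be written as
\[
\sqrt{\rho_a^*}\,\partial_tu_a+\nabla\big(c_a^2r_a-\tfrac14\eps_a^2\Delta r_a+\Theta_a\big)=b_aE,
\]
where $\Theta_a-\frac12\sqrt{\rho_a^*}|u_a|^2$ is a quadratic term. With $k=|\xi|$, let
\[
\mathsf M(k)=\operatorname{diag}(d_1,\dots,d_S)+bb^T,\qquad d_a=c_a^2k^2+\tfrac14\eps_a^2k^4 .
\]
Let $\omega_1^2\le\dots\le\omega_S^2$ be its eigenvalues and $\varphi_j$ its real orthonormal eigenvectors. Set $\omega_0=(|b|^2+c_0^2k^2)^{1/2}$.

For $y_a=\sqrt{\rho_a^*}|\nabla|^{-1}\dv u_a$ we have
\[
\partial_tr=-|\nabla|y-\dv(ru),\qquad \partial_ty=\mathsf M|\nabla|^{-1}r+|\nabla|\Theta,
\]
where $ru=(r_au_a)_a$. By \eqref{con}, the field $A=-\mathbb Pu_a/e_a$ does not depend on $a$. It satisfies $B=\curl A$, $\mathbb PE=-A_t$ and $A_{tt}+\omega_0^2A=\mathbb P\sum b_ar_au_a$. Define
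\[
z_0=\omega_0A+iA_t,\qquad z_j=\varphi_j\cdot(\omega_j|\nabla|^{-1}r-iy)\quad(1\le j\le S).
\]
Then $(\partial_t+i\omega_j)z_j=N_j$, with
\begin{equation}\label{diag}
N_0=i\mathbb P\sum_ab_ar_au_a,\qquad N_j=-\omega_j\varphi_j\cdot|\nabla|^{-1}\dv(ru)-i\varphi_j\cdot|\nabla|\Theta .
\end{equation}
Conversely, $A=\omega_0^{-1}\re z_0$, $A_t=\im z_0$, and, with sums over $j\ge1$,
\begin{equation}\label{inv}
r=\sum\frac{k\varphi_j}{\omega_j}\re z_j,\quad y=-\sum\varphi_j\im z_j,\quad \mathbb QE=-\frac{\nabla}{|\nabla|}\sum\frac{b\cdot\varphi_j}{\omega_j}\re z_j .
\end{equation}
Set $\vartheta_j=1$ for $j=0,S$ (the Klein--Gordon branches) and $\vartheta_j=0$ otherwise (the acoustic branches).

\begin{lemma}\label{L:sym}
The following hold uniformly in $\eps\in[0,1]$.

{\rm(i)} The maps $U\mapsto z_j$ and $(\re z_j,\im z_j)\mapsto U$ have symbols in $\mathcal M$, and $\varphi_j\in\mathcal M$. The symbol $\omega_j/k^{1-\vartheta_j}$ and its inverse obey the bounds of $\mathcal M$ for $k\le4$, and $\omega_j/k^2$ obeys them for $k\ge1/4$.

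{\rm(ii)} For each $j$ and $K$ there is $\varrho\gtrsim K_-^{\vartheta_j}$ such that $\omega_j'\approx\varrho$ and $|\omega_j^{(l)}|\les\varrho K^{1-l}$ for $k\approx K$ and each $l\ge2$.

{\rm(iii)} There are $k_0\geq1$ and an integer $m\ge2$ such that $\omega_j''\gtrsim k^{-4}$ for $k\ge k_0$, and $\sum_{l=2}^m|\omega_j^{(l)}|\gtrsim1$ for $0\le k\le 100k_0$.
\end{lemma}

\begin{proof}
For $k>0$ we have $d_1<\dots<d_S$ and $b_a\ne0$. So the eigenvalues are simple, and they are the roots of $1+\sum b_a^2/(d_a-\lambda)=0$. The largest one is at least $|b|^2$. It remains simple at $k=0$, with eigenvector $b/|b|$. For $j<S$ put $\lambda=k^2\nu$. The equation becomes
\[
k^2+\sum_a\frac{b_a^2}{c_a^2+\eps_a^2k^2/4-\nu}=0 .
\]
At $k=0$ it has one simple root in $(c_j^2,c_{j+1}^2)$, because its left side increases with $\nu$. The eigenvector is proportional to $(b_a/(c_a^2+\eps_a^2k^2/4-\nu))_a$.

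Thus $\omega_j$ and $\varphi_j$ are real analytic in $(k,\eps)$ up to $k=0$. Moreover $\varphi_S=b/|b|+O(k^2)$, while $\omega_j\approx k$ and $b\cdot\varphi_j=O(k^2)$ near $k=0$ for $1\le j<S$. Also
\[
2\omega_j\omega_j'=\sum_ad_a'\varphi_{j,a}^2\ge2c_1^2k\qquad(j\ge1).
\]
Together with $b\cdot r=\dv E$, this gives (i) and (ii) for bounded $k$.

Now let $k$ be large. By \eqref{H1} and \eqref{H2}, $|d_a-d_{a'}|\gtrsim k^2$ for $a\ne a'$ on the complex disc with center $k$ and radius $k/10$. On this disc, perturbation theory shows that $\omega_j^2-d_j-b_j^2=O(k^{-2})$ and that $\varphi_j$ is within $O(k^{-2})$ of a coordinate vector. Hence $\omega_j\approx k+\eps k^2$ for $j\geq 1$, and Cauchy's estimates give (i) and (ii).

Write $(d_j+b_j^2)^{1/2}=|\gamma|$ with $\gamma(k)=(b_j,c_jk,\eps_jk^2/2)$. Since $\gamma\cdot\gamma''\ge0$,
\[
|\gamma|''\ge\frac{|\gamma|^2|\gamma'|^2-(\gamma\cdot\gamma')^2}{|\gamma|^3}\ge\frac{b_j^2|\gamma'|^2}{|\gamma|^3}\gtrsim\frac1{k^2|\gamma|}.
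\]
On the other hand, Cauchy's estimates give $(\omega_j-|\gamma|)''=O(k^{-4}|\gamma|^{-1})$. This proves the first part of (iii). All assertions on $\omega_0$ for large $k$ follow from its explicit formula.

In particular, for each $\eps$ the analytic function $\omega_j''$ is not identically zero. So at every point of $[0,100k_0]\times[0,1]$ some $k$-derivative of $\omega_j$ of order at least two is nonzero. The second part of (iii) follows by compactness.
\end{proof}

\subsection{The linear estimates}

With $m$ as in Lemma \ref{L:sym}, fix
\[
q=100m,\quad p=\frac{2q}{q-1},\quad\eta=\frac1{2q-2},\quad\beta=\frac5{2q},\quad\kappa=\frac1{32}.
\]
Then $2/p+1/q=1$, $(1+2\eta)/p=1/2$ and $\beta<\kappa/m$. Put $w=\jx^{-1/2-\eta}$. On a given time interval we use the norms
\begin{align*}
X_\infty&:\ \|f\|_{L^\infty L^2},& X_2&:\ \|wf\|_{L^2L^2},\\
X_p&:\ \|\jx^{-1/2}f\|_{L^pL^2},& X_q&:\ \|\jx^{-\beta}f\|_{L^qL^2},\\
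Y_p&:\ \|\jx^{1/2+\beta}f\|_{L^pL^\infty},& Y_q&:\ \|\jx f\|_{L^qL^\infty},\\
F_p&:\ \|\jx^{1/2}f\|_{L^{p'}L^2},& F_q&:\ \|\jx^\beta f\|_{L^{q'}L^2}.
\end{align*}
A superscript $l$ means that the norm is summed over $Z^\alpha f$, $|\alpha|\le l$. \emph{Without a superscript, $l=20$ for the $X$ and $F$ norms, and $l=10$ for the $Y$ norms.} H\"older's inequality gives $X_2\cap X_\infty\subset X_p$ and $X_p\cap X_\infty\subset X_q$. Placing the factor with fewer vector fields in a $Y$ norm, we also get
\begin{align}
\|fg\|_{F_p}&\les\|f\|_{Y_p}\|g\|_{X_q}+\|f\|_{X_p}\|g\|_{Y_q},\label{p1}\\
\|fg\|_{F_q}&\les\|f\|_{Y_p}\|g\|_{X_p}+\|f\|_{X_p}\|g\|_{Y_p}.\label{p2}
\end{align}

\begin{lemma}\label{L:lin}
Let $\omega=\omega_j$, $\vartheta=\vartheta_j$, and $(\partial_t+i\omega)z=f+g$. Set
\[
I_l=\|P_Kz(0)\|_l+K_-^{-\vartheta/2}\|P_Kf\|_{F_p^l}+K_-^{1/(2q)}\|P_Kg\|_{F_q^l}.
\]
Then
\begin{gather}
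\|P_Kz\|_{X^l_\infty}+K_-^{\vartheta/2}\|P_Kz\|_{X_2^l\cap X_p^l}+K_-^{-1/(2q)}\|P_Kz\|_{X_q^l}\les I_l,\label{l1}\\
K_-^{\vartheta/2}\|P_Kz\|_{Y_p^l}+\|P_Kz\|_{Y_q^l}\les K_-^{1/2-\kappa}\langle K\rangle^2I_{l+3}.\label{l2}
\end{gather}
Estimate \eqref{l1} also holds with $P_K$ replaced by $\sum_{K\ge1}P_K$ and $K_-$ by $1$.
\end{lemma}

\begin{proof}
Since $Z$ commutes with $\omega$, we may take $l=0$. We first consider a free solution $z=e^{-it\omega}\phi$, with $\hat\phi$ supported in $K/4\le|\xi|\le4K$.

\textit{The $X$ norms.} Let $1/2<s<3/2$. Summing Lemma \ref{L:trace} over dyadic $R\ge1$ gives
\[
\Big\|\jx^{-s}\int_{S^2}e^{ikx\cdot\nu}\hat\phi(k\nu)d\nu\Big\|\les k^{-1}\min(k,1)^{s-1/2}\|\hat\phi(k\,\cdot)\|_{L^2(S^2)} .
\]
Plancherel's theorem in $t$ and Lemma \ref{L:sym}(ii) yield
\[
\|\jx^{-s}z\|_{L^2L^2}\les K_-^{s-1/2-\vartheta/2}\|\phi\|.
\]
The choice $s=1/2+\eta$ gives the bound in $X_2$, and hence in $X_p$. The choice $s=5/4$, interpolated with $X_\infty$, gives the bound in $X_q$. The same proof applies if $\hat\phi$ is supported in $|\xi|\ge1/4$.

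\textit{One-dimensional estimates.} Let $\zeta\geq 0$ be a smooth cutoff, equal to $1$ on $[1/4,4]$ and supported in $[1/8,8]$. Put $J(t,s)=\int e^{iks-it\omega(k)}\zeta(k/K)dk$. By Lemmas \ref{L:vdc} and \ref{L:sym}(iii), $|J|\les\min(K,\langle K\rangle^2|t|^{-1/m})$. Here, for bounded $K$, we split the integral into boundedly many intervals on each of which one derivative $\omega^{(l)}$, $2\le l\le m$, is bounded away from zero. Hence
\begin{equation}\label{J}
|J|\les K_-^{1-\theta}\langle K\rangle^2|t|^{-\theta/m},\qquad0\le\theta\le1 .
\end{equation}
If $\varrho|t|\ge C|s|$, two integrations by parts give $|J|\les K(K\varrho|t|)^{-2}$.

Let $\Gamma(t,s)=\int e^{iks-it\omega(k)}\gamma(k)dk$, with $\gamma$ supported in $[K/4,4K]$. The $TT^*$ argument, \eqref{J} with $\theta=2m/q\le2\kappa$, and the Hardy--Littlewood--Sobolev inequality give
\begin{equation}\label{G1}
\|\Gamma\|_{L^q_tL^\infty_s}\les K_-^{1/2-\kappa}\langle K\rangle\|\gamma\|_{L^2}.
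\end{equation}
Next let $R\ge1/K_-$. We use \eqref{J} with $\theta=2\kappa$ for $|t|\le2CR/\varrho$, and the nonstationary bound for the other times. This gives
\begin{align*}
\int\sup_{|s|\le2R}|J|\,dt&\les K_-^{1-2\kappa}\langle K\rangle^2(R/\varrho)^{1-2\kappa/m}+\frac1{K\varrho R}\\
&\les K_-^{1-2\kappa-\vartheta}\langle K\rangle^2R^{1-2\kappa/m}.
\end{align*}
By $TT^*$ and Young's inequality,
\begin{equation}\label{G2}
\|\Gamma\|_{L^2_tL^\infty(|s|\le R)}\les K_-^{1/2-\kappa-\vartheta/2}\langle K\rangle R^{1/2-\kappa/m}\|\gamma\|_{L^2}.
\end{equation}
Since $|\Gamma|\les K^{1/2}\|\gamma\|_{L^2}$, the bound \eqref{G2} also holds with $L^p_t$ in place of $L^2_t$.

\textit{The $Y$ norms.} For $\nu\in S^2$, let $\Gamma(t,s,\nu)$ correspond to $\gamma(k)=k\hat\phi(k\nu)$. Then
\begin{equation}\label{rad0}
z(t,x)=c\int_{S^2}(\partial_s\Gamma)(t,x\cdot\nu,\nu)\,d\nu .
\end{equation}
Use polar coordinates with axis $x$ and colatitude $\theta$, so that
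\[
|x|\sin\theta\,\partial_s\Gamma=\partial_\theta\nu\cdot\nabla_\nu\Gamma-\frac{d}{d\theta}\Gamma(t,|x|\cos\theta,\nu).
\]
Integrating in $\theta$ and using $H^3(S^2)\subset C^1(S^2)$, we obtain
\begin{equation}\label{rad}
|x|\,|z(t,x)|\les\sum_{|\alpha|\le3}\ \sup_{|s|\le|x|}\|\Omega_\nu^\alpha\Gamma(t,s,\cdot)\|_{L^2(S^2)} .
\end{equation}
The function $\Omega_\nu^\alpha\Gamma$ corresponds to $\Omega^\alpha\phi$. Also $\int_{S^2}\|k\hat\phi(k\nu)\|^2_{L^2(dk)}d\nu=c\|\phi\|^2$. By Minkowski's inequality we may therefore apply \eqref{G1} and \eqref{G2} inside the $L^2(S^2)$ norm.

We use \eqref{rad0} for $|x|\le1/K_-$, where $\partial_s$ costs a factor $K$, and \eqref{rad} elsewhere. Then \eqref{G1} gives the bound in $Y_q$. By \eqref{G2}, the shell $|x|\approx R$ contributes a factor $R^{\beta-\kappa/m}$ to the bound in $Y_p$, and so does the central ball, with $R=1/K_-$. These factors are summable because $\beta<\kappa/m$.

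\textit{The sources.} The duals of the $X_p$ and $X_q$ estimates bound the $H^l_Z$ norm of $\int e^{is\omega}P_K(f+g)ds$ by $I_l$. We compose this with the estimates for free solutions. Lemma \ref{L:CK} then gives the retarded estimates, since $p',q'<2$ and all time exponents on the left are at least $2$.
\end{proof}

The next lemma takes the place of the damping. The treatment of $H_a$ follows \cite{MS}.

\begin{lemma}\label{L:mor}
Let $v=(v_a)$ solve \eqref{wave} with a right side $f\in L^1L^2$. Put $\bv=(v_t,\nabla v,\eps\nabla^2v)$, and assume $(v,\bv)\in C([0,T];L^2)$. Let $g$ denote the coefficients of the $H_a$. Assume that $\|g\|_{L^\infty}$ is small and that $g^\sharp=|g|+|\nabla_{t,x}g|$ is bounded. Then
\[
\|\bv\|^2_{X_\infty^0\cap X_2^0}\les\|\bv(0)\|^2+\|v\|^2_{X^0_\infty\cap X_2^0}+\iint\Big(|f|\,|(v,\bv)|+g^\sharp|(v,\bv)|^2\Big)dxdt .
\]
\end{lemma}

\begin{proof}
By mollifying in $x$ and using Friedrichs' commutator lemma, we may assume that $v$ is smooth in $x$. Let $\chi$ be the radial function with $\chi'(\ell)=\int_0^\ell\langle s\rangle^{-1-2\eta}ds$. Then $\nabla^2\chi\ge w^2I$, and $|\nabla^l\chi|\les\jx^{1-l}$ for $l\ge1$. The operator $\mathcal L=\nabla\chi\cdot\nabla+\frac12\Delta\chi$ is antisymmetric, and
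\[
[\Delta,\mathcal L]=2\partial_i\chi_{ij}\partial_j+\tfrac12\Delta^2\chi .
\]
Antisymmetry gives
\[
\int v_{tt}\cdot\mathcal Lv=\frac d{dt}\int v_t\cdot\mathcal Lv,\qquad\sum_a\int b_a(b\cdot v)\mathcal Lv_a=\int(b\cdot v)\mathcal L(b\cdot v)=0 .
\]
For each component,
\begin{align*}
-\int\Delta v\,\mathcal Lv&=\int\chi_{ij}v_iv_j-\frac14\int v^2\Delta^2\chi\ge\|w\nabla v\|^2-C\|wv\|^2,\\
\int\Delta^2v\,\mathcal Lv&=\int\Big(2\chi_{ij}v_{ik}v_{jk}+2\chi_{ijk}v_{ik}v_j+\tfrac12v\Delta v\,\Delta^2\chi\Big)\\
&\ge\|w\nabla^2v\|^2-C\|wv\|^2 .
\end{align*}
In the last step we used $\|w\nabla v\|\le\sigma\|w\nabla^2v\|+C_\sigma\|wv\|$ with $\sigma$ small.

Multiplying the constant coefficient part of \eqref{wave} by $-w^2v$ gives
\[
-\frac d{dt}\int w^2v\cdot v_t+\|wv_t\|^2+O\big(\|w(v,\nabla v,\eps\nabla^2v)\|^2\big).
\]
Multiplying it by $v_t$ gives the time derivative of
\[
\mathcal E=\frac12\int\Big(|v_t|^2+\sum_a\big(c_a^2|\nabla v_a|^2+\tfrac14\eps_a^2|\Delta v_a|^2\big)+(b\cdot v)^2\Big)dx .
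\]
So we choose the multiplier $v_t+\tau(\mathcal Lv-\tau w^2v)$, with $\tau>0$ small and fixed. It produces a time derivative and a term bounded below by $c\|w\bv\|^2-C\|wv\|^2$.

It remains to treat $H_a=g^{\mu\nu}\partial_\mu\partial_\nu$, where $g^{\mu\nu}$ is symmetric and $\partial_0=\partial_t$. The multiplier has the form $\ell^\lambda\partial_\lambda v+\ell v$, with coefficients bounded in $C^1$. Its product with $H_av$ equals
\[
\partial_\mu\big(g^{\mu\nu}\partial_\nu v\,(\ell^\lambda\partial_\lambda v+\ell v)\big)-\tfrac12\partial_\lambda\big(\ell^\lambda g^{\mu\nu}\partial_\mu v\,\partial_\nu v\big)+O\big(g^\sharp|(v,\bv)|^2\big).
\]
The total quantity under the time derivative is thus $\mathcal E+O\big((\tau+\|g\|_{L^\infty})\|(v,\bv)\|^2\big)$. Integration in time finishes the proof.
\end{proof}

\subsection{The a priori estimates}

Consider a solution on $[0,T]$ with $V\in C([0,T];H_Z^{20})$. Let $\delta=\delta_T$ be the least constant such that, for all $K\le1$,
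\begin{equation}\label{bX}
\begin{gathered}
\|V\|_{X_\infty}\le\delta,\qquad\|V_K\|_{X_p}\le\delta K^{-1/2},\\
\|V_K\|_{X_q}\le\delta K^{1/(2q)},\qquad\|G_K\|_{X_p}\le\delta K^{1/4},
\end{gathered}
\end{equation}
and
\begin{equation}\label{bY}
\|V_K\|_{Y_p}\le\delta K^{-\kappa},\quad\|V_K\|_{Y_q}\le\delta K^{1/2-\kappa},\quad\|G_K\|_{Y_p}\le\delta K^{3/4-\kappa}.
\end{equation}
Let $\delta_Y\le\delta$ be the least constant in \eqref{bY} alone. By Lemma \ref{L:sob}, each spatial norm occurring here, divided by the stated power of $K$, is $\les\|V(t)\|_{20}$. Hence $\delta_T$ is finite and continuous in $T$, and $\delta_{0+}\les\Lambda_0$.

\begin{lemma}\label{L:ap}
If $\delta$ is small enough, independently of $\eps$ and $T$, then $\delta\les\Lambda_0+\delta^{3/2}$.
\end{lemma}

\begin{proof}
Put $\Lambda=\Lambda_0+\delta\delta_Y$.

\medskip\noindent\textbf{Step 1. The quadratic terms.} Summing \eqref{bX} and \eqref{bY} over $K$ gives
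\[
\|V\|_{X_q}+\|G\|_{X_p}\les\delta,\qquad\|V\|_{Y_q}+\|G\|_{Y_p}\les\delta_Y .
\]
Apply $Z^\alpha$, $|\alpha|\le20$, to $\Phi(V)G_iV_l$. In each resulting product, at most one factor carries more than $10$ vector fields. If it is $G_i$, we put it in $X_p$ and put $V_l$ in $Y_q$. Otherwise we put $G_i$ in $Y_p$, and the most differentiated of the other factors in $X_q$. The remaining factors are bounded, by Lemma \ref{L:sob}. Thus every quadratic term $Q$ satisfies
\begin{equation}\label{quad}
\|Q\|_{F_p}\les\delta\delta_Y,\qquad\|Q\|_{X_\infty}+\|Q\|_{X_2}+\|Q\|_{X_p}\les\delta^2 .
\end{equation}
Here the $X_\infty$ bound is the algebra property of $H_Z^{20}$. The last two bounds follow by interpolating between $L^{p'}L^2$ and $L^\infty L^2$.

\medskip\noindent\textbf{Step 2. The low frequencies.} Let $K<1$. We claim that the quantity $I_{20}$ of Lemma \ref{L:lin} for $z_j$ satisfies
\begin{equation}\label{Ilow}
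I_{20}\les\Lambda K^{1/4}\ \text{ if }\vartheta_j=0,\qquad I_{20}\les\Lambda K^{1/(2q)}\ \text{ if }\vartheta_j=1 .
\end{equation}
The data contribute $O(\Lambda_0K^{1/4})$, by Lemma \ref{L:sym}(i).

\textit{Step 2.1. The terms $\Theta_a$.} Drop the index $a$. By \eqref{p1}, for $L\le1$,
\[
\|u_L\cdot u_{\le L}\|_{F_p}+\|u_L\cdot u_{\le L/2}\|_{F_p}\les\delta\delta_Y\big(L^{-\kappa}+L^{-1/2}L^{1/2-\kappa}\big).
\]
Only the terms with $L\ge K/8$ contribute to $P_K|u|^2$. Together with \eqref{quad}, this gives
\[
\|P_K|\nabla|\Theta\|_{F_p}\les\delta\delta_YK^{1-\kappa},
\]
which is acceptable in both cases of \eqref{Ilow}.

\textit{Step 2.2. The terms $r_au_a$.} If $\vartheta_j=0$, these terms carry the factor $\omega_j\approx K$ in \eqref{diag}, and \eqref{quad} suffices. If $\vartheta_j=1$, write $P_K(ru)=P_K(f+g)$ with
\[
f=r_{\le8K}\,u_{\le K},\qquad g=\sum_{K<L\le1}r_{\le8L}\,u_L .
\]
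Recall that $r$ is a component of $G$. By \eqref{p1} and \eqref{p2},
\begin{align*}
\|f\|_{F_p}&\les\delta\delta_Y\big(K^{3/4-\kappa}+K^{1/4}K^{1/2-\kappa}\big)\les\delta\delta_YK^{3/4-\kappa},\\
\|g\|_{F_q}&\les\delta\delta_Y\sum_{L\le1}\big(L^{3/4-\kappa}L^{-1/2}+L^{1/4}L^{-\kappa}\big)\les\delta\delta_Y .
\end{align*}
Their contribution to $I_{20}$ is $\les\delta\delta_Y(K^{1/4-\kappa}+K^{1/(2q)})$. This proves \eqref{Ilow}.

\textit{Step 2.3. Conclusion for $K<1$.} By \eqref{inv} and Lemma \ref{L:sym}(i), $V_K$ is obtained from the $P_Kz_j$ by multipliers in $\mathcal M$. In $G_K$, the modes with $\vartheta_j=1$ carry an additional factor $K$. Lemmas \ref{L:mult} and \ref{L:lin} therefore give all the bounds \eqref{bX}, \eqref{bY} for $K<1$, with $C\Lambda$ in place of $\delta$. They also give
\begin{equation}\label{low}
\sum_{K<1}\Big(\|V_K\|_{X_\infty}+\|r_K\|_{X_2}+\|\nabla P_Kz_0\|_{X_p\cap X_\infty}\Big)\les\Lambda .
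\end{equation}

\medskip\noindent\textbf{Step 3. The high frequencies, with loss of derivatives.} Let $K\ge1$. By \eqref{list}, \eqref{diag} and \eqref{quad}, $\|P_KN_j\|_{F_p}\les K^2\delta\delta_Y$. Giving up seven derivatives, we get $I_{13}\les K^{-5}\Lambda$. The passage from $z_j$ to $V$ costs one factor $K$. So \eqref{l2} gives
\begin{equation}\label{highY}
\|V_1\|_{Y_p}+\|V_1\|_{Y_q}\les\sum_{K\ge1}K\cdot K^2\cdot K^{-5}\Lambda\les\Lambda .
\end{equation}
Estimate \eqref{l1} gives $\|P_Kr\|_{X_2\cap X_\infty}\les K^2\Lambda$. We use this for $K\le L$, and Lemma \ref{L:mult} for the frequencies above $L$. With \eqref{low}, \eqref{list} and \eqref{quad}, we obtain, for every $L\ge1$,
\begin{equation}\label{lot}
\|n\|_{X_2\cap X_\infty}\le C_L(\Lambda_0+\delta^2)+CL^{-1}\|\nabla n\|_{X_2\cap X_\infty}.
\end{equation}

\medskip\noindent\textbf{Step 4. The highest-order estimates.}

\textit{Step 4.1. The densities.} For $|\alpha|\le20$, the function $v=Z^\alpha n$ solves \eqref{wave} with right side $f=Z^\alpha Q-[Z^\alpha,H]n$. Each term of $H$ contains a spatial derivative. So the commutator is a sum of products
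\[
Z^{\alpha_1}g\;Z^{\alpha_2}\nabla_{t,x}n,\qquad|\alpha_1|,|\alpha_2|\le20,\quad|\alpha_1|+|\alpha_2|\le21 .
\]
Here $g$ is a smooth function of $(r,u)$ that vanishes at $0$, and $\nabla_{t,x}n$ is a sum of terms $\Phi(V)G_i$. Again at most one factor carries more than $10$ vector fields, and the argument of Step 1 gives $\|f\|_{F_p^0}\les\delta^2$.

By \eqref{e1} and \eqref{bern}, $g^\sharp\les|V|+|\nabla V|$. Hence $\|g^\sharp\|_{Y_q^0}\les\delta$. By \eqref{list} and \eqref{quad}, $\|(v,\bv)\|_{X_p^0}\les\delta$. The integral in Lemma \ref{L:mor} is therefore at most
\[
\|f\|_{F_p^0}\|(v,\bv)\|_{X_p^0}+\|g^\sharp\|_{Y_q^0}\|(v,\bv)\|_{X_p^0}^2\les\delta^3 .
\]
We sum over $\alpha$, insert \eqref{lot}, and absorb its last term by fixing $L$ large. This gives
\[
\|(n,n_t,\nabla n,\eps\nabla^2n)\|_{X_2\cap X_\infty}\les\Lambda_0+\delta^{3/2}.
\]
Using \eqref{list} and \eqref{quad} once more, we conclude that
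\begin{equation}\label{top1}
\|(r,\nabla r,\eps\nabla^2r,\dv u,\dv E)\|_{X_p\cap X_\infty}\les\Lambda_0+\delta^{3/2}.
\end{equation}

\textit{Step 4.2. The curls.} The equation for $z_0$ loses no derivative, since $\|\nabla N_0\|_{F_p}\les\delta^2$. The last assertion of Lemma \ref{L:lin} and \eqref{low} give $\|\nabla z_0\|_{X_p\cap X_\infty}\les\Lambda$. Now $\curl u_a=-e_a\curl A$, $\curl E=-\curl A_t$ and $\curl B=-\Delta A$. These are multipliers in $\mathcal M$ applied to the real and imaginary parts of $\nabla z_0$. Hence
\begin{equation}\label{top2}
\|(\curl u,\curl E,\curl B)\|_{X_p\cap X_\infty}\les\Lambda .
\end{equation}

\medskip\noindent\textbf{Step 5. Closing the estimates.} The gradient of a vector field is obtained from its divergence and curl by multipliers in $\mathcal M$. So \eqref{top1}, \eqref{top2} and Lemma \ref{L:mult} give
\[
\|\nabla U\|_{X_p\cap X_\infty}\les\Lambda_0+\delta^{3/2}.
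\]
This bounds $V_1$, and hence $G_1$, in $X_p\cap X_\infty\subset X_q$. Together with Step 2.3, \eqref{low} and \eqref{highY}, it gives all of \eqref{bX} and \eqref{bY} with the constant $C(\Lambda_0+\delta^{3/2})$.
\end{proof}

\subsection{Global existence and the semiclassical limit}

\noindent\textbf{Proof of Theorem \ref{T1}.} Let $\eps>0$. Lemma \ref{L:ap} and the continuity of $\delta_T$ give $\delta_T\le C\Lambda_0$ as long as the solution exists, provided that $\Lambda_1$ is small. If also $C\Lambda_1\le\delta_*$, Lemma \ref{L:loc} extends the solution to all times. Estimate \eqref{main} follows from \eqref{bX} and \eqref{bY}.

By \eqref{main}, $W^\eps$ solves the classical system with a force of size $O(\eps^2)$ in $L^\infty L^2$, and it is bounded in $W^{1,\infty}(\R^+\times\R^3)$. The classical system is symmetric hyperbolic, with energy
\[
\int\Big(\sum_a\big(h_a'(\rho_a)|\dot\rho_a|^2+\rho_a|\dot u_a|^2\big)+|\dot E|^2+c_0^2|\dot B|^2\Big)dx
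\]
for a difference $\dot W$ of two solutions. Gronwall's inequality gives
\begin{equation}\label{cauchy}
\sup_{0\le t\le T}\|W^\eps(t)-W^{\eps'}(t)\|\le C_T(\eps^2+\eps'^2).
\end{equation}
By interpolation, $W^\eps$ converges in $C([0,T];H^{19}_Z)$ to a solution $W^0$ of the classical system. The same energy estimate shows that it is unique. The bounds \eqref{bX} and \eqref{bY} pass to the limit by lower semicontinuity.

Now let $\eps\in[0,1]$. Steps 1--3 apply on $[0,\infty)$, and show that each $P_KN_j$ lies in $F_p+F_q$. So $e^{it\omega_j}P_Kz_j(t)$ converges in $L^2$ as $t\to\infty$. The bounds of Steps 2 and 3 are summable in $K$, so $e^{it\omega_j}z_j(t)$ converges too. The limits define $W_+$ through \eqref{inv}. Finally, $W_t$ is bounded, so
\begin{equation}\label{tail}
\|W(t)\|_{L^\infty}^{q+1}\les\int_t^\infty\|W(s)\|_{L^\infty}^qds ,
\end{equation}
and the right side tends to zero. \qed

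\medskip\noindent\textbf{Proof of Theorem \ref{T2}.} The first assertion follows from \eqref{cauchy}. It implies convergence in $L^\infty$ on bounded time intervals. Let $\delta_Y^\eps(T)$ be the least constant in \eqref{bY} on the interval $[T,\infty)$, and set
\[
\bar\delta=\lim_{T\to\infty}\ \limsup_{\eps\to0}\ \delta_Y^\eps(T).
\]
By \eqref{tail}, it is enough to prove that $\bar\delta=0$.

Fix $T_1$ and apply Duhamel's formula from the time $T_1$. Every source bound in Steps 2 and 3 contains the factor $\delta\delta_Y$. Hence, for $T\ge T_1$,
\begin{equation}\label{contr}
\delta_Y^\eps(T)\le\ell^\eps(T)+C\Lambda_0\,\delta_Y^\eps(T_1),
\end{equation}
where $\ell^\eps(T)$ is the least constant in \eqref{bY}, on $[T,\infty)$, for the linear solution with data $z_j^\eps(T_1)$. We claim that $\limsup_{\eps\to0}\ell^\eps(T)\to0$ as $T\to\infty$.

For $K<1$, the Duhamel formula on $[0,T_1]$ and \eqref{diag} give
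\[
K^{-1/4}\|P_Kz_j^\eps(T_1)\|_{20}\les K^{-1/4}\|P_KW_0\|_{20}+T_1K^{3/4}\qquad\text{if }\vartheta_j=0 .
\]
If $\vartheta_j=1$, then \eqref{Ilow} gives $\|P_Kz_j^\eps(T_1)\|_{20}\les K^{1/(2q)}$. Both bounds tend to zero as $K\to0$. By \eqref{l2} and \eqref{highY}, very small and very large frequencies therefore contribute arbitrarily little to $\ell^\eps$, uniformly in $\eps$ and $T$.

For each of the finitely many remaining $K$, we have $P_Kz_j^\eps(T_1)\to P_Kz_j^0(T_1)$ in $H_Z^{13}$. By \eqref{l2} and density, we may replace these data by $P_K\phi$, with a fixed Schwartz function $\phi$. For such data and large $t$, the function $\Gamma$ in \eqref{rad0} and its derivatives are $O(t^{-1/m})$. They are $O(t^{-2})$ for $|s|\le ct$. Both bounds are uniform in $\eps$. By \eqref{rad0} and \eqref{rad}, the free solution $z$ satisfies
\[
\jx|Z^\alpha z|\les t^{-1/m},\qquad\jx^{1/2+\beta}|Z^\alpha z|\les t^{-1/2+\beta-1/m}.
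\]
The right sides belong to $L^q(1,\infty)$ and $L^p(1,\infty)$ respectively. This proves the claim.

In \eqref{contr} we let $\eps\to0$, then $T\to\infty$, and then $T_1\to\infty$. We obtain $\bar\delta\le C\Lambda_0\bar\delta$. Thus $\bar\delta=0$ when $\Lambda_1$ is small. \qed

\end{document}
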